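\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{problem}{Problem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}

\title{Packing by unequal balls and measuring residual sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Remove disjoint open balls from the $d$-dimensional cube. Let $h_d$ be the infimum of the Hausdorff dimension of what is left, and let $g_d$ be the infimum of those $\alpha$ for which the balls can exhaust the volume of the cube with a finite sum of $\alpha$-powers of radii. Larman showed in the 1960s that $d-h_d<0.97$. We find the order of magnitude of $d-h_d$ and $d-g_d$: up to absolute constant factors, both are equal to the largest density of a packing of $\mathbb{R}^d$ by balls with radii between $1/2$ and $1$. In particular, they are exponentially small and agree with the sphere packing density up to a factor $O(d)$. We also raise Larman's planar bound from $1.03$ to $5/4$, the conjectured value being $1.3056\ldots$
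\end{abstract}

\maketitle

\section{Introduction}\label{sect:intro}

Let $Q=(0,1)^d$, $d\geq 2$. By a \textit{packing} we mean a finite or countable family of pairwise disjoint open Euclidean balls $B_i$, whose radii are denoted by $r_i$. If all balls lie in $Q$, the set $R=\overline{Q}\setminus\bigcup_i B_i$ is the \textit{residual set} of the packing, and the packing is \textit{solid} if $\Vol(R)=0$. Solid packings exist by Vitali's theorem. Two numbers measure how efficient they can be; here $\dim$ is the Hausdorff dimension.
$$h_d=\inf\left\{\dim R:\ R\text{ is the residual set of a packing in }Q\right\},$$
$$g_d=\inf\Big\{\alpha:\ \sum_i r_i^\alpha<\infty\text{ for some solid packing in }Q\Big\}.$$

Wesler \cite{wes60} proved that $\sum r_i^{d-1}=\infty$ for every solid packing. The following problem goes back to the work of Melzak \cite{mel66}, Hirst \cite{hir67}, and Larman \cite{lar66a,lar66b,lar67}.

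\begin{problem}\label{prob:main}
How small can $h_d$ and $g_d$ be, and how do they depend on $d$?
\end{problem}

In the plane the expected answer is given by the Apollonian packing. Its exponent of convergence coincides with the dimension of its residual set \cite{boy73} and is equal to $1.3056\ldots$ \cite{mcm98}.

\begin{conjecture}[see \cite{mel66}]\label{conj:apol}
The Apollonian packing is optimal: $h_2=g_2=1.3056\ldots$
\end{conjecture}

Larman \cite{lar67} proved that $h_2>1.03$. Slicing then gives $d-h_d<0.97$ in all dimensions (see \cite{lar66a}). Maio and Ntalampekos \cite{mai24} extended the planar theorem, without an explicit constant, to packings by smooth curves with a curvature bound. For osculatory packings in higher dimensions there are computations and heuristic estimates, for instance \cite{far10}. To our knowledge, Larman's bound has remained the best one valid for all packings, and it was not known whether $d-h_d$ tends to $0$.

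We solve Problem \ref{prob:main} up to absolute constant factors in the codimension. Let $\delta_d$ be the largest density of a packing of $\mathbb{R}^d$ by congruent balls, and let $\Delta_d$ be the supremum of densities of packings of $\mathbb{R}^d$ with all radii in $[1/2,1]$. We prove that
\begin{equation}\label{eq:main}
c\,\Delta_d\leq d-g_d\leq d-h_d\leq C\,\Delta_d .
\end{equation}
Here and below, $c$ and $C$ are positive absolute constants which may change from line to line. Since $\delta_d\leq\Delta_d\leq 2d\,\delta_d$, the codimension is exponentially small, and finding its exponential rate is the same problem as finding that of $\delta_d$. The constant $C$ in (\ref{eq:main}) is too large to be useful in low dimensions, so we treat the plane separately and show that $h_2\geq 5/4$. This improves Larman's bound for every $d$. It does not settle Conjecture \ref{conj:apol}, which remains open.

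Our starting point is an idea of Glazyrin \cite{gla19}, who used it for coverings of a convex body by smaller homothets. He weighs a homothet by the $\alpha$-power of its coefficient, lets finitely many large homothets do most of the work, and covers an exceptional set of dimension less than $\alpha$ by small ones at a negligible cost. We apply this splitting to packings, with the residual set as the exceptional set. It is used most directly in the plane, where it turns an inequality for finitely many disks into a bound on Hausdorff dimension. In high dimensions we split the balls near a point into at most two large ones and a negligible remainder. Our construction iterates the scheme of Rogers \cite{rog57} and \cite[Section 5]{gla19}, in which randomly translated large bodies are followed by smaller ones. The other tools are classical: Blichfeldt's inequality \cite{bli29}, the mass distribution principle, and the method of Voronoi cells combined with Euler's formula \cite{fej53}.

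Section \ref{sect:basic} recalls two relations between the numbers $h_d$ and $g_d$. In Section \ref{sect:low} we prove the last inequality in (\ref{eq:main}), in a local form that applies to any container. Section \ref{sect:disks} deals with disks. In Section \ref{sect:up} we construct efficient packings, complete the proof of (\ref{eq:main}), and restate it in terms of $\delta_d$.

\section{Residual sets and sums of powers}\label{sect:basic}

We write $B(x,r)$ for the open ball with center $x$ and radius $r$, and $\kappa_d$ for the volume of the unit ball. The ratio $\kappa_{d-1}/\kappa_d$ lies between $c\sqrt d$ and $C\sqrt d$. The next proposition is due to Larman \cite{lar66a,lar66b}; we include the short proof.

\begin{proposition}\label{prop:basic}
For all $d\geq2$, $h_d\leq g_d$ and $h_{d+1}\geq h_d+1$.
\end{proposition}

\begin{proof}
Take a solid packing with $\sum r_i^\alpha<\infty$, where $\alpha\leq d$. By Wesler's theorem, $\alpha>d-1$. For $0<t<1$, the $t$-neighborhood of $R$ has volume at most
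$$O(t)+\kappa_d\sum_{r_i<t}r_i^d+d\kappa_d\,t\sum_{r_i\geq t}r_i^{d-1}=O(t^{d-\alpha}),$$
where the first term accounts for points outside $Q$. Hence $R$ can be covered by $O(t^{-\alpha})$ balls of radius $t$, and $\dim R\leq\alpha$.

Now take a packing in the $(d+1)$-dimensional cube. Each section of $R$ by a hyperplane parallel to a facet and crossing the cube is the residual set of a $d$-dimensional packing, so its dimension is at least $h_d$. The slicing inequality \cite[Theorem 7.7]{mat95} gives $\dim R\geq h_d+1$.
\end{proof}

We will need a few facts about densities. The supremum defining $\Delta_d$ does not change if we only allow packings that are periodic with respect to $M\mathbb{Z}^d$, where $M$ runs over the multiples of a prescribed number. To see this, cut a large cube out of a dense packing and repeat it. The same holds for $\delta_d$. Next,
\begin{equation}\label{eq:dens}
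2^{-d}\leq\delta_d\leq\Delta_d\leq 2d\,\delta_d\leq d(d+2)2^{-d/2}.
\end{equation}
The first inequality is Minkowski's and the last one is Blichfeldt's \cite{bli29}. For the third, divide $[1/2,1]$ into $d$ intervals whose endpoints have ratio $2^{1/d}$. Shrinking the balls of one class to a common radius loses at most half of their volume.

\section{Lower bounds on the dimension $h_d$}\label{sect:low}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:low}
Let $\{B_i\}$ be any packing in $\mathbb{R}^d$ and let $U$ be an open set not covered by its balls. Then $\dim\left(U\setminus\bigcup_i B_i\right)\geq d-C\Delta_d$. In particular, $h_d\geq d-C\Delta_d$.
\end{theorem}

We will spread a unit mass over the space and insert the balls one scale at a time. The mass caught by a new ball is moved to the free space nearby. The main task is to show that this raises the density of the mass by a factor of at most $1+C\Delta_d$ per scale. The first lemma is a local form of the definition of $\Delta_d$.

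\begin{lemma}\label{lem:local}
Let $B_i=B(x_i,r_i)$ be a finite packing with $r_i\in[1/2,1]$, and let $\phi_i\geq0$. Then
$$\sum_i\phi_i\Vol(B_i)\leq\Delta_d\int_{\mathbb{R}^d}\max_i\ \phi_i\mathbf{1}_{B(x_i,2)}(z)\,dz .$$
\end{lemma}

\begin{proof}
By integration over the level sets of $\phi$, it is enough to consider $\phi_i=1$. Let $V=\sum\Vol(B_i)$ and $S=\bigcup B(x_i,2)$, and fix $L$ larger than the diameter of $S$. Take a packing with radii in $[1/2,1]$ and density $\Delta'$, periodic with respect to $M\mathbb{Z}^d$ for a multiple $M$ of $L$. Translate it uniformly at random, delete the balls with centers in $S+L\mathbb{Z}^d$, and insert the balls $B_i+L\mathbb{Z}^d$. The result is again a periodic packing, so its expected density satisfies
$$\Delta'\left(1-\frac{\Vol(S)}{L^d}\right)+\frac{V}{L^d}\leq\Delta_d .$$
Letting $\Delta'\to\Delta_d$, we get $V\leq\Delta_d\Vol(S)$.
\end{proof}

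In the next two lemmas we consider a packing with all radii at least $1/2$. Its balls of radius at most $1$ are called \textit{small}. The \textit{window} of a small ball $B_i=B(x_i,r_i)$ is $W_i=B(x_i,d)$, and its volume is $w=\kappa_dd^d$. We will use the elementary inequality
\begin{equation}\label{eq:blich}
\sum_{1\leq i<j\leq m}\Vert c_i-c_j\Vert^2\leq m\sum_{i=1}^m\Vert c_i-z\Vert^2,
\end{equation}
valid for any points $c_1,\ldots,c_m,z$.

\begin{lemma}\label{lem:medium}
There is an absolute constant $\gamma>0$ such that the balls of radius at most $25d$ cover a part of any window of volume at most $C(1+\gamma)^{-d}w\ln d$.
\end{lemma}

\begin{proof}
Let the window be $W=B(0,d)$, and let $B(a,r)$, $r\leq 25d$, be a ball of the packing meeting $W$. By the Brunn--Minkowski inequality, the function
$$\psi(\lambda)=\left(\Vol(B(a,\lambda r)\cap W)/\kappa_d\right)^{1/d}$$
is concave for $\lambda\geq1$. We compare $\psi(5)$ with $\psi(1)$.

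Suppose $r\leq d/2$ and pick $p\in B(a,r)\cap W$. The ball with center $(1-2r/d)p$ and radius $2r$ lies in $B(a,5r)\cap W$. Hence $\psi(5)\geq 2r\geq2\psi(1)$.

Suppose $r>d/2$. Then $W\subset B(a,5r)$, so $\psi(5)=d$. The ball $B(a,r)$ is not small, so it does not contain $0$, and $r\leq\Vert a\Vert\leq26d$. Every $z\in B(a,r)\cap W$ therefore satisfies $2\,z\cdot a\geq\Vert z\Vert^2$. With $\mu=1/1352$ we get
$$\Vert z-\mu a\Vert^2\leq(1-\mu)\Vert z\Vert^2+\mu^2\Vert a\Vert^2\leq\left(1-\tfrac1{2704}\right)d^2 .$$
Hence $\psi(5)\geq(1+\frac1{5408})\psi(1)$.

In both cases, concavity gives $\psi(1.1)\geq\frac{39}{40}\psi(1)+\frac1{40}\psi(5)\geq(1+\gamma)\psi(1)$ with $\gamma=10^{-6}$.

Now divide the radii into at most $C\ln d$ classes of the form $[t,1.1t]$. If a point lies in $m$ of the dilated balls $B(a,1.1r)$ from one class, then (\ref{eq:blich}) gives $2m(m-1)\leq1.21^2m^2$, so $m\leq3$. The balls of this class thus cover a part of $W$ of volume at most $3(1+\gamma)^{-d}w$.
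\end{proof}

Let $F_i$ be the part of $W_i$ not covered by any ball of the packing.

\begin{lemma}\label{lem:kernel}
If $d$ is sufficiently large, then all sets $F_i$ have positive volume and, for every $y\in\mathbb{R}^d$,
$$\sum_{i:\ y\in W_i}\frac{\Vol(B_i)}{\Vol(F_i)}\leq C\Delta_d ,$$
where the sum is over small balls.
\end{lemma}

\begin{proof}
We may assume that the sum is not empty. Below, $i$ runs over its indices, so that $\Vert x_i-y\Vert<d$ and $W_i\subset B(y,2d)$. Lemma \ref{lem:local} gives
\begin{equation}\label{eq:count}
\sum_i\Vol(B_i)\leq\Delta_d\Vol(B(y,d+2))\leq e^2\Delta_d\,w .
\end{equation}

Call a ball of the packing \textit{large} if its radius exceeds $25d$ and it meets $B(y,2d)$. A large ball contains a ball of radius $25d$ centered within $27d$ of $y$. Since $3\cdot50^2>9\cdot27^2$, inequality (\ref{eq:blich}) shows that there are at most two large balls. None of them contains $x_i$, so each covers at most half of $W_i$. If there are fewer than two, then $\Vol(F_i)\geq w/4$ by Lemma \ref{lem:medium}, and (\ref{eq:count}) finishes the proof.

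Assume there are two large balls, $B(a_1,R_1)$ and $B(a_2,R_2)$. Put
$$s_j(z)=\Vert z-a_j\Vert-R_j,\qquad s(z)=\max\{s_1(z),s_2(z)\}.$$
These functions are $1$-Lipschitz, and $s_j(x_i)\geq1/2$. One of the two balls lies in a half-space at distance $s(x_i)$ from $x_i$, and the other covers at most half of $W_i$. Together they leave uncovered a part of $W_i$ of volume at least
$$\min\{s(x_i),\sqrt d\}\,\kappa_{d-1}(d^2-d)^{(d-1)/2}\geq c\,w\min\left\{\frac{s(x_i)}{\sqrt d},1\right\}.$$
This is at least $cw/(2\sqrt d)$, so for large $d$ the balls from Lemma \ref{lem:medium} take away at most half of it. Therefore,
\begin{equation}\label{eq:free}
\frac1{\Vol(F_i)}\leq\frac Cw\left(1+\frac{\sqrt d}{s(x_i)}\right).
\end{equation}

Let $Z$ be the set of points $z\in B(y,d+2)$ with $s_1(z)>-2$ and $s_2(z)>-2$. If $z\in B(x_i,2)$, then $z\in Z$ and $s(z)+3\leq s(x_i)+5\leq11s(x_i)$. By Lemma \ref{lem:local},
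\begin{equation}\label{eq:weighted}
\sum_i\frac{\Vol(B_i)}{s(x_i)}\leq11\Delta_d\int_Z\frac{dz}{s(z)+3}.
\end{equation}

We integrate along lines parallel to $a_2-a_1$. Let $z\in B(y,2d)$, $l_j=\Vert z-a_j\Vert$, $l=\Vert a_2-a_1\Vert$, and let $\theta$ be the angle at $a_1$ in the triangle $a_1a_2z$. We have $-3d<s_j(z)<4d$ and $l\geq R_1+R_2$. Hence $l_1>22d$ and $l_1+l_2-l<8d$. By the law of cosines,
$$2l_1l(1-\cos\theta)=(l_1+l_2-l)(l_2+l-l_1)\leq16dl,$$
so $\cos\theta>1/2$. Thus, inside $B(y,2d)$, the derivative of $s_1$ in the direction of $a_2-a_1$ is at least $1/2$. By symmetry, that of $s_2$ is at most $-1/2$.

It follows that on the line through a point $z\in Z$, the set $Z$ extends by at most $2(s_1(z)+2)$ on one side of $z$ and by at most $2(s_2(z)+2)$ on the other. Its length on this line is at most $4(s(z)+3)$ for each of its points $z$. So each line contributes at most $4$ to the integral in (\ref{eq:weighted}), and the integral is at most
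$$4\kappa_{d-1}(d+2)^{d-1}\leq Cw/\sqrt d .$$
Combining this with (\ref{eq:count}), (\ref{eq:free}), and (\ref{eq:weighted}) proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:low}]
Since $\Delta_d\geq2^{-d}$, the statement is trivial in any bounded range of dimensions once $C$ is large enough. So we assume that Lemma \ref{lem:kernel} applies and denote its right-hand side by $\varepsilon$.

Choose an uncovered point $x\in U$ and $\rho_0>0$ with $B(x,(2d+4)\rho_0)\subset U$. Put $\rho_k=2^{-k}\rho_0$, and let $A_k$ be the complement of the union of the balls of radius greater than $\rho_k$. The sets $A_k$ are closed and decreasing.

The set $A_0\cap B(x,\rho_0)$ has positive volume. Indeed, only finitely many balls of radius greater than $\rho_0$ meet $B(x,\rho_0)$. At most two of them have $x$ on the boundary, and in this case they have a common tangent hyperplane at $x$. So there are points arbitrarily close to $x$ outside the closures of all these balls.

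Define random points $X_k\in A_k$ as follows. Let $X_0$ be uniform in $A_0\cap B(x,\rho_0)$. If $X_k\in A_{k+1}$, put $X_{k+1}=X_k$. Otherwise $X_k$ lies in a ball $B(x_i,r_i)$ with $\rho_{k+1}<r_i\leq\rho_k$, and we choose $X_{k+1}$ uniformly in $B(x_i,d\rho_k)\cap A_{k+1}$. Let $f_k$ be the density of $X_k$. We apply Lemma \ref{lem:kernel}, scaled by $\rho_k$, to the balls of radius greater than $\rho_{k+1}$. It shows that the step is well defined and that
$$\Vert f_{k+1}\Vert_\infty\leq(1+\varepsilon)\Vert f_k\Vert_\infty .$$

Since $\Vert X_{k+1}-X_k\Vert\leq(d+1)\rho_k$, the points converge to a limit $X$ with $\Vert X-X_k\Vert\leq(2d+2)\rho_k$. This limit lies in $U\cap\bigcap_kA_k=U\setminus\bigcup_iB_i$. For any $z$ and $k$,
$$\mathbb{P}\big(X\in B(z,\rho_k)\big)\leq\Vert f_0\Vert_\infty(1+\varepsilon)^k\kappa_d\big((2d+3)\rho_k\big)^d=O(\rho_k^{\alpha}),\qquad\alpha=d-\log_2(1+\varepsilon).$$
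By the mass distribution principle, $\dim(U\setminus\bigcup_iB_i)\geq\alpha\geq d-2\varepsilon$.

Finally, $Q$ is connected and is not a ball, so no packing in $Q$ covers it. Taking $U=Q$ gives the bound on $h_d$.
\end{proof}

\section{Packings of disks}\label{sect:disks}

In the plane, a careful estimate of the free area next to the disks gives an explicit bound.

\begin{theorem}\label{thm:disks}
The residual set of any packing of disks in a square has positive $5/4$-dimensional Hausdorff measure. In particular, $h_2\geq5/4$.
\end{theorem}

Throughout this section $H=0.9$. The first lemma concerns three disks around a point.

\begin{lemma}\label{lem:three}
Let three disjoint disks of radii $r_1,r_2,r_3\geq1$ be at the same distance $h\in(0,H)$ from a point $v$. Put $p_i=h/r_i$ and $S=\sum_{i<j}(p_i+p_j)^{-1/2}$. Then $4h(H-h)S\leq5.3$.
\end{lemma}

\begin{proof}
Let $u_i$ be the unit vector pointing from $v$ to the $i$-th center. By the law of cosines, disjointness implies
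$$u_i\cdot u_j\leq1-\frac2{(1+p_i)(1+p_j)}\qquad(i\neq j).$$
For $\lambda\geq0$, we expand the squared norm of $(1+p_1)u_1+(1+p_2)u_2+\lambda(1+p_3)u_3$ and obtain
$$2+p_1+p_2+\lambda(1+p_3)\geq2\sqrt{1+2\lambda}.$$
Choosing $\sqrt{1+2\lambda}=2/(1+p_3)$ gives $p_1+p_2\geq\frac{(1-p_3)^2}{2(1+p_3)}$, which is a form of Descartes' circle theorem. Since $\sqrt{2(1+p_3)}\leq(3+p_3)/2$,
$$(p_1+p_2)^{-1/2}\leq\eta(p_3),\qquad\text{where }\eta(p)=\frac{3+p}{2(1-p)} .$$
The same holds for the other two pairs. The function $\eta$ is increasing and convex on $[0,1)$. With $p=\max p_i\leq h$, we get
$$S\leq3\eta(p)\qquad\text{and}\qquad S\leq\eta(p)+2/\sqrt p .$$

If $p\leq0.25$, the first bound gives $S\leq6.5$. If $0.25\leq p\leq0.45$, so does the second, because it is convex in $p$ and is less than $6.2$ at both endpoints. In these two cases $4h(H-h)S\leq0.81\cdot6.5<5.3$.

If $p\geq0.45$, then $h(H-h)\leq p(H-p)$. We use the tangent line bounds $\frac{0.9-p}{1-p}\leq\frac{9-5p}8$ and $8\sqrt p\leq3+\frac{16}3p$:
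\begin{align*}
4h(H-h)S&\leq2p(3+p)\frac{0.9-p}{1-p}+8\sqrt p\,(0.9-p)\\
&\leq2.7+8.55p-\tfrac{41}6p^2-1.25p^3\leq2.7+8.55p-7.3p^2<5.3 .\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:collar}
Consider a packing of $N$ disks with radii $r_i\geq1$. Let $E$ be the set of points outside the disks and within distance $H$ of their union. Then
$$\Area(E)\geq\sum_{i=1}^N(0.54\pi r_i-3.2).$$
\end{lemma}

\begin{proof}
By continuity we may move the centers slightly, so that the closed disks are disjoint and no point is equidistant from four of them. The \textit{clearance} of a point is its distance to the nearest disk. Assigning each point to its nearest disk produces a Voronoi diagram with $N$ cells, each star-shaped about the corresponding center. All vertices have degree three, so by Euler's formula there are at most $2N$ of them.

We keep the part of the diagram with clearance less than $H$. If an edge between two disks crosses the segment joining their centers, we cut it there. This gives finitely many \textit{pieces}. Consider a piece between disks of radii $r$ and $r'$ with centers at distance $l$. Use polar coordinates $(\varrho,\theta)$ about the first center, with $\theta$ measured from the direction of the second. The bisector of the two disks is given by
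$$\frac1\varrho=\frac{2(r'-r+l\cos\theta)}{l^2-(r'-r)^2}.$$
Up to reflection, the piece corresponds to an interval $0\leq\theta_1\leq\theta\leq\theta_2$, and the clearance increases along it. Let $h\leq H$ be the clearance at its upper end $\theta=\theta_2$. Either $h=H$ or this end is a vertex of the diagram. The piece is seen from each of the two centers through an arc of the corresponding circle. We prove two estimates for these arcs.

First, the area between an arc and the piece is at least $0.3h$ times the length of the arc. Indeed, $\xi=1-r/\varrho$ has the form $\xi_0+b(1-\cos\theta)$ with $\xi_0,b\geq0$. Since $(1-\cos\theta)/\theta^2$ decreases on $(0,\pi]$,
$$\xi(\theta)\geq\zeta\,(\theta/\theta_2)^2\quad\text{on }[0,\theta_2],\qquad\text{where }\zeta=\xi(\theta_2)=\frac h{r+h}\leq\frac12 .$$
The area per unit angle is $\frac12(\varrho^2-r^2)=r^2\sum_{n\geq1}\frac{n+1}2\xi^n$. It increases with $\theta$, so its mean over $[\theta_1,\theta_2]$ is at least its mean over $[0,\theta_2]$. Using $rh=r^2\zeta/(1-\zeta)$, we see that the latter is at least
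$$r^2\sum_{n\geq1}\frac{n+1}{2(2n+1)}\zeta^n\geq r^2\left(\frac\zeta3+\frac{3\zeta^2}{10}+\frac{\zeta^3}{4(1-\zeta)}\right)=rh\left(\frac13-\frac\zeta{30}-\frac{\zeta^2}{20}\right)\geq0.3rh .$$

Second, the two arcs have total length at most $4h\,(h/r+h/r')^{-1/2}$. To see this, put $g=(l-r-r')/2\geq0$ and consider the triangle formed by the two centers and the upper end of the piece. The tangents from its vertices to its incircle have lengths $r+g$, $r'+g$, and $h-g$. Since $r,r'\geq1\geq h$, its inradius $\sigma$ satisfies
$$\sigma^2\leq\frac{(r+g)(r'+g)}{r+r'+2g}(h-g)\leq\frac{rr'}{r+r'}(1+g)(h-g)\leq\frac{rr'}{r+r'}\,h .$$
The arc on the first circle has length at most $r\theta_2\leq2r\tan(\theta_2/2)=2r\sigma/(r+g)\leq2\sigma$. The same bound holds for the other arc, which proves the estimate.

Now we compare $\Area(E)$ with $0.3H=0.27$ times the total length of the circles. Outside the arcs described above, a cell contains the whole collar of width $H$, and there is no deficit. By the first estimate, a piece causes a deficit of at most $0.3(H-h)$ times the length of its two arcs. This vanishes unless the upper end of the piece is a vertex. A vertex is the upper end of at most three pieces, one for each pair of its disks. By the second estimate and Lemma \ref{lem:three}, their total deficit is at most $0.3\cdot5.3=1.59$. Hence
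$$\Area(E)\geq0.27\sum_i2\pi r_i-1.59\cdot2N.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disks}]
Put $\alpha=5/4$. The set $R$ is compact, so it suffices to show that $\sum_k\rho_k^\alpha\geq c$ for every finite covering of $R$ by open disks $D_k$ of radii $\rho_k<1$.

Let $D$ be the union of all integer translates of the disks $D_k$. The compact set $\overline Q\setminus D$ is covered by the disjoint open disks of the packing, so only finitely many of them meet it. We keep only these disks, denote their radii by $r_i$, and repeat them periodically. The kept disks and $D$ cover the plane, and no kept disk is contained in any $D_k$.

For $t>0$, let $E_t$ be the set of points outside the kept disks of radius at least $t$ and within distance $Ht$ of their union. Let $m(t)$ be the area of $E_t\cap Q$. We apply Lemma \ref{lem:collar}, scaled by $t$, to an $M\times M$ block of periods, divide by $M^2$, and let $M\to\infty$. Comparing the result with the covering of the plane just described, we get
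\begin{equation}\label{eq:scale}
\sum_{r_i\geq t}(0.54\pi r_it-3.2t^2)\leq m(t)\leq\sum_{r_i<t}\pi r_i^2+\sum_k\Area(E_t\cap D_k).
\end{equation}

If $t\geq\rho_k$, we bound $\Area(E_t\cap D_k)$ by $\pi\rho_k^2$. Suppose $t<\rho_k$. A kept disk contributing to $E_t\cap D_k$ comes within distance $t$ of the boundary circle of $D_k$. For $t\leq r\leq\rho_k$, such disks with radii in $[r,2r)$ lie in the $5r$-neighborhood of this circle. So there are at most $C\rho_k/r$ of them, and each contributes area at most $Crt$. There are at most $C$ such disks of radius at least $\rho_k$, and each contributes at most $C\rho_kt$. Summing over dyadic values of $r$ gives
$$\Area(E_t\cap D_k)\leq C\rho_kt\ln(2\rho_k/t).$$

We multiply (\ref{eq:scale}) by $t^{\alpha-3}$ and integrate over $(0,\infty)$. All integrals converge because $1<\alpha<2$, and the result is
$$\left(\frac{0.54\pi}{\alpha-1}-\frac{3.2}\alpha-\frac\pi{2-\alpha}\right)\sum_ir_i^\alpha\leq C\sum_k\rho_k^\alpha .$$
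The coefficient on the left equals $2.16\pi-2.56-\frac43\pi>0.03$. On the other hand, comparing areas gives
$$1\leq\pi\sum_ir_i^2+\pi\sum_k\rho_k^2\leq\pi\sum_ir_i^\alpha+\pi\sum_k\rho_k^\alpha .$$
The last two displays show that $\sum_k\rho_k^\alpha\geq c$.
\end{proof}

Proposition \ref{prop:basic} carries the bound to all dimensions.

\begin{corollary}
For all $d\geq2$, $g_d\geq h_d\geq d-3/4$.
\end{corollary}

\section{Upper bounds on the exponent $g_d$}\label{sect:up}

It remains to show that Theorem \ref{thm:low} has the right order. We fill the cube with smaller and smaller copies of one dense packing.

\begin{lemma}\label{lem:build}
Let $t\in(0,1]$, $q\in(0,1)$, and $\beta=qt$. Suppose there is a periodic packing $P$ of $\mathbb{R}^d$ with radii in $[t,1]$ whose density $\delta>0$ satisfies
$$4\delta(1+q)^d\leq1-\delta-\beta .$$
Then $d-g_d\geq\dfrac\delta{2\ln(1/\beta)}$.
\end{lemma}

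\begin{proof}
Put $\sigma_k=\sigma_0\beta^k$, where $2d\sigma_0\leq1/4$ and $\kappa_d\sigma_0\leq\delta/2$. At step $k=0,1,\ldots$ we add finitely many balls with radii in $[t\sigma_k,\sigma_k]$. Let $a_k$ be the volume of the part of $Q$ uncovered before this step, and let $v_k$ be the total volume of the added balls. We show by induction that one can arrange
\begin{equation}\label{eq:step}
\delta a_k/2\leq v_k\leq\delta a_k .
\end{equation}

If this holds at the earlier steps, then $a_k\geq(1-\delta)^k\geq\beta^k$, and $v_j\leq\delta a_k(1-\delta)^{j-k}$ for $j<k$. Let $G$ be the set of points $x$ such that $B(x,\sigma_k)$ lies in $Q$ and misses the earlier balls. An uncovered point of $Q$ outside $G$ is within $\sigma_k$ of the boundary of $Q$ or of an earlier ball. Points of the first kind have volume at most $2d\sigma_k\leq a_k/4$.

A ball of radius $r$ added at step $j<k$ has $\sigma_k/r\leq q\beta^{k-j-1}$. By convexity,
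$$(1+\sigma_k/r)^d-1\leq\beta^{k-j-1}(1+q)^d .$$
So the points of the second kind have volume at most
$$\sum_{j<k}v_j\beta^{k-j-1}(1+q)^d\leq\frac{\delta(1+q)^d}{1-\delta-\beta}\,a_k\leq\frac{a_k}4 .$$

Thus $\Vol(G)\geq a_k/2$. In a random translate of $\sigma_kP$, the balls with centers in $G$ have expected total volume $\delta\Vol(G)\geq\delta a_k/2$. Fix a translate achieving at least this value. Each of its balls has volume at most $\kappa_d\sigma_k^d\leq\delta a_k/2$. We add the balls with centers in $G$ one by one until their total volume first reaches $\delta a_k/2$. Then (\ref{eq:step}) holds.

By (\ref{eq:step}), $a_k\leq e^{-k\delta/2}$, so the resulting packing is solid. For $\alpha<d$,
$$\kappa_d\sum_ir_i^\alpha\leq\sum_kv_k(t\sigma_k)^{\alpha-d}\leq(t\sigma_0)^{\alpha-d}\sum_ke^{-k\delta/2}\beta^{k(\alpha-d)} .$$
This series converges if $(d-\alpha)\ln(1/\beta)<\delta/2$.
\end{proof}

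\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that, for all $d\geq2$,
$$c\,\Delta_d\leq d-g_d\leq d-h_d\leq C\,\Delta_d .$$
\end{theorem}

\begin{proof}
The second and third inequalities are Proposition \ref{prop:basic} and Theorem \ref{thm:low}. For the first, use Lemma \ref{lem:build} with $t=1/2$, $q=1/4$, and a packing of density $\delta\in[\Delta_d/2,\Delta_d]$. By (\ref{eq:dens}), $(5/4)^d\Delta_d\to0$. So the hypothesis of the lemma holds for large $d$, and $d-g_d\geq\Delta_d/(4\ln8)$. In each of the finitely many remaining dimensions, a sufficiently sparse packing $P$ shows that $d-g_d>0$, and we decrease $c$ accordingly.
\end{proof}

The result can also be stated through packings of congruent balls alone.

\begin{theorem}\label{thm:congruent}
For all sufficiently large $d$,
$$\frac{d\,\delta_d}{32\ln(d\,2^d\delta_d)}\leq d-g_d\leq d-h_d\leq C\,d\,\delta_d .$$
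\end{theorem}

\begin{proof}
The upper bound follows from Theorem \ref{thm:main} and (\ref{eq:dens}). Put $L=\ln(d\,2^d\delta_d)$. By (\ref{eq:dens}), $\ln d\leq L\leq3d/8$ for large $d$. We use Lemma \ref{lem:build} with $t=1$, $q=1-2L/d\geq1/4$, and $\delta\in[\delta_d/2,\delta_d]$. Since
$$(1+q)^d\leq2^de^{-L}=\frac1{d\,\delta_d},$$
we have $4\delta(1+q)^d\leq4/d\leq2L/d-\delta$ for large $d$, as the lemma requires. It remains to note that $\ln(1/q)\leq(1-q)/q\leq8L/d$.
\end{proof}

The two sides in Theorem \ref{thm:congruent} differ by a factor $O(d)$, and only by a factor $O(\ln d)$ if $2^d\delta_d$ grows polynomially. The left side is increasing in $\delta_d$. We may therefore insert Klartag's bound $\delta_d\geq cd^22^{-d}$ \cite{kla25} on the left and the bound $\delta_d\leq2^{-(0.599+o(1))d}$ of Kabatiansky and Levenshtein \cite{kab78} on the right.

\begin{corollary}
As $d\to\infty$,
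$$\frac{c\,d^3}{2^d\ln d}\leq d-g_d\leq d-h_d\leq2^{-(0.599+o(1))d}.$$
\end{corollary}

Any better bound on $\delta_d$ transfers in the same way. Conversely, by Theorem \ref{thm:congruent}, the exponential gap in this corollary cannot be closed without closing it for sphere packings.

\end{document}
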